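\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,enumerate,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\1}{\mathbf 1}
\newcommand{\EE}{\mathcal E}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\numberwithin{equation}{section}

\begin{document}
\title{Sharp asymptotics in Anderson's orthogonality catastrophe}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the power law for the ground state overlap of two free Fermi gases in a container of size $L$ in $\R^n$ that differ by a bounded, compactly supported potential of fixed sign. Outside a set of Fermi energies $E$ of vanishing measure, the squared overlap is at most $L^{-\kappa\gamma(E)+o(1)}$, with equality whenever the potential does not change the number of levels below $E$. Here $\gamma$ is given by scattering data, while $\kappa$ depends on the container: it is $1$ for centered balls, $2$ for cubes, and $n$ for almost every box. We also obtain a polynomial lower bound for arbitrary containers.
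\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge1$, and let $\Omega\subset\R^n$ be a bounded open set containing the origin. Let $H^0$ be the Dirichlet Laplacian on $L\Omega$, and let $H_V=H^0+V$, where $V$ is a fixed potential with compact support. The ground state of $N$ non-interacting fermions is the Slater determinant of the first $N$ eigenfunctions. Anderson \cite{A1} discovered that the ground states with and without $V$ become orthogonal when $L\to\infty$ at fixed density. This effect underlies the X-ray edge singularity in metals \cite{ND}. The overlap is expected to decay like a power of $L$, with an exponent given by the squares of the scattering phase shifts \cite{A2,YY}. In this paper, we aim to prove such a law, including the lower bound.

To be specific, let $e_j^0$ and $e_k^V$ be orthonormal eigenbases of $H^0$ and $H_V$, ordered by increasing eigenvalue. Let $N^0(E)$ and $N_V(E)$ be the numbers of eigenvalues in $(-\infty,E]$. The overlap at the Fermi energy $E>0$ is
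\begin{equation}\label{overlap}
S_L(E)=\det\big(\langle e_k^V,e_j^0\rangle\big)_{1\le j,k\le N},\qquad N=N^0(E).
\end{equation}
The first rigorous power bounds are due to K\"uttler--Otte--Spitzer \cite{KOS} for $n=1$ and Gebert--K\"uttler--M\"uller \cite{GKM} for all $n$. For bounded $V\ge0$, Gebert--K\"uttler--M\"uller--Otte \cite{GKMO} proved that, along subsequences and for almost every $E$,
\begin{equation}\label{gkmo}
|S_L(E)|^2\le L^{-\gamma_0(E)+o(1)},\qquad \gamma_0(E)=\frac1{\pi^2}\Big\|\arcsin\Big|\frac{\mathcal S(E)-1}2\Big|\Big\|_{HS}^2,
\end{equation}
where $\mathcal S(E)$ is the scattering matrix. Their theorem also allows a background potential. See Frank--Pushnitski \cite{FP} for a related result in infinite volume.

Much less is known about lower bounds. A non-matching one is proved in \cite{KOS} for weak potentials in one dimension. Gebert \cite{G} found the exact exponent for a point interaction at the center of a three-dimensional ball, using a product formula special to rank one perturbations. Kn\"orr--Otte--Spitzer \cite{KnOS} treated a one-dimensional magnetic model. To our knowledge, for potentials in dimension $n\ge2$ neither the exact exponent nor a polynomial lower bound was known.

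\subsection{Main results}
We assume throughout that $V$ is bounded, compactly supported, not zero, and of fixed sign $\sigma=\pm1$. No symmetry is required. Let $\xi(E)$ be the spectral shift function of the pair $(-\Delta,-\Delta+V)$ on $\R^n$. Write the eigenvalues of $\mathcal S(E)$ as $e^{2i\delta_j}$, with $\delta_j=-\sigma\pi\beta_j$ and $0\le\beta_j<1$. We define
\begin{equation}\label{gamma}
\gamma(E)=|\xi(E)|-\sum_j\beta_j(1-\beta_j).
\end{equation}
For potentials of fixed sign, $\nu=|\xi|-\sum_j\beta_j$ is a nonnegative integer, see Pushnitski \cite{Pu}. Thus
\[\gamma=\nu+\frac1{\pi^2}\sum_j\delta_j^2\ge\gamma_0.\]
We have $\nu=0$ when $|\xi|<1$, and $\gamma=\gamma_0$ when $|\xi|\le\frac12$. Let
\[\EE_L=\{E>0:\ N^0(E)=N_V(E)\}.\]

\begin{theorem}\label{main}
Let $\Omega$ and $\kappa$ be as in one of the following cases.
\begin{enumerate}[\rm(a)]
\item $\Omega$ is a ball centered at the origin, or $n=1$ and $\Omega$ is an interval; $\kappa=1$.
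\item $n\ge2$ and $\Omega$ is a cube, or $n=2$ and $\Omega$ is a rectangle; $\kappa=2$.
\item $n\ge3$ and $\Omega$ is a rectangular box whose side lengths lie outside a certain null subset of $(0,\infty)^n$; $\kappa=n$.
\end{enumerate}
Then for every compact interval $I\subset(0,\infty)$ and every $\eps>0$, there are sets $\mathcal B_L\subset I$ with $|\mathcal B_L|\to0$ as $L\to\infty$ such that
\begin{align}
|S_L(E)|^2&\le L^{-\kappa\gamma(E)+\eps}\quad\text{for } E\in I\setminus\mathcal B_L,\label{upper}\\
|S_L(E)|^2&\ge L^{-\kappa\gamma(E)-\eps}\quad\text{for } E\in (I\cap\EE_L)\setminus\mathcal B_L.\label{lower}
\end{align}
\end{theorem}

Case (a) is Anderson's geometry. It confirms the predicted law, and it shows that \eqref{gkmo} is attained in every dimension when $|\xi|\le\frac12$. Cases (b) and (c) show that the exponent is not determined by the scattering data alone. In particular, on a cube in dimension $n\ge2$ the exponent in \eqref{gkmo} is too small by a factor of two, even for arbitrarily weak potentials.

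The set $\EE_L$ consists of the energies at which the two ground states with chemical potential $E$ have the same particle number. Off $\EE_L$ these states are exactly orthogonal in Fock space. There the determinant \eqref{overlap} may vanish too, since a level crossing can change the occupation number of a symmetry sector. Our second theorem shows that $\EE_L$ has positive density wherever $|\xi|<1$, and it gives a lower bound for every container.

\begin{theorem}\label{general}
Let $\Omega$ be any bounded open set containing the origin, and let $I\subset(0,\infty)$ be a compact interval. Then
\begin{equation}\label{density}
\liminf_{L\to\infty}|I\cap\EE_L|\ge\int_I(1-|\xi(E)|)\,dE
\end{equation}
and
\begin{equation}\label{poly}
\limsup_{L\to\infty}\frac1{\log L}\int_{I\cap\EE_L}\log|S_L(E)|^{-2}\,dE\le n\int_I|\xi(E)|\,dE.
\end{equation}
\end{theorem}

We do not treat potentials that change sign, and we make no claim about the size of $\EE_L$ where $|\xi|\ge1$.

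\subsection{Proof methods}
Our starting point is the method of Huang--Wang--Zhang \cite{HWZ} for eigenfunctions with critically singular potentials. They compare the perturbed and unperturbed spectral projections directly. Their difference is expanded in the two eigenbases, with coefficients given by a divided difference times $\langle Ve_k^V,e_j^0\rangle$, and the sum is split dyadically according to the distance from the given frequency $\la$. Two features of this method matter here. For critical potentials each dyadic piece obeys the same bound, which produces a logarithm. Also, on flat tori the method works down to windows of length $\la^{-1}$.

After dilation, our impurity becomes the scaling-critical potential $L^2V(Lx)$ on $\Omega$, at frequency $\la=L\sqrt E$. The logarithm, which is a loss in \cite{HWZ}, is now the main term. Unit windows correspond to the energy scale $L^{-1}$, where the argument of \cite{GKMO} stops. Windows of length $\la^{-1}$ correspond to the scale $L^{-2}$, and they account for the factor two on cubes. The idea that the level spacing cuts off the logarithm is familiar from random matrix models of quantum dots \cite{VLG,HUB}.

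The difficulty in the lower bound is that $|S_L|^2=\det(1-G)$, where $G$ is a product of spectral projections. A single eigenvalue of $G$ close to $1$ changes the exponent, and it cannot be seen in the moments of $G$ studied in \cite{GKMO,FP}. We get around this by inserting the weight $|H-E|^{1/2}$. For potentials of fixed sign this gives an exact identity, Lemma \ref{identity}, which expresses $|S_L|^2$ through eigenvalue ratios and a determinant $\det(1+G')$ with $G'\ge0$. The latter is stable enough to be computed one block of scales at a time. The passage to logarithmic variables and the way the scattering matrix enters are as in \cite{GKMO,FP}.

\subsection{Paper structure}
Section 2 collects facts from scattering theory and two estimates in Schatten classes. Section 3 contains the determinant identity, the proof of Theorem \ref{general}, and the main argument under two conditions on the container. Section 4 evaluates the main term. Section 5 verifies the two conditions and completes the proof of Theorem \ref{main}.

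\subsection{Notations}
We write $X\ls Y$ if $X\le CY$ with $C$ independent of $L$ and of $E\in I$. Subscripts indicate dependence on auxiliary parameters. The singular values of $T$ are $s_j(T)$, and $\|T\|_p^p=\sum_js_j(T)^p$. Convergence in measure refers to $E\in I$ as $L\to\infty$. A quantity is \emph{negligible} if its quotient by $\log L$ tends to zero in measure.

\section{Preliminary}
Fix $I=[E_1,E_2]\subset(0,\infty)$. Let $X=2(E_2+\|V\|_\infty+1)$ and $E_*=E_2+X$. Let $W=|V|$, and let $\chi$ be the indicator function of an open ball $B$ centered at the origin and containing $\operatorname{supp}V$. For $0\le g\le1$ put $H_g=H^0+gV$. The heat kernel of $H_g$ is at most $e^{t\|V\|_\infty}$ times the free one, so uniformly in $g$
\begin{equation}\label{weyl}
\Tr\big(\chi\1_{(-\infty,E_*]}(H_g)\big)\ls1,\qquad \Tr\1_{(-\infty,E_*]}(H_g)\ls L^n.
\end{equation}
Let $\xi_L=|N^0-N_V|$. The spectral averaging formula of Birman--Solomyak \cite{BS,Si} states that for Borel functions $f\ge0$
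\begin{equation}\label{bs}
\int f\xi_L=\int_0^1\Tr\big(W^{1/2}f(H_g)W^{1/2}\big)dg.
\end{equation}
In particular $\int_{-\infty}^{E_*}\xi_L\ls1$.

Next, we recall some standard scattering theory, see \cite{Y}. On $L^2(\R^n)$ let
\[K_g(z)=W^{1/2}(-\Delta+gV-z)^{-1}W^{1/2}=(1+\sigma gK_0(z))^{-1}K_0(z).\]
The operator $K_0(z)$ is norm continuous in the upper half-plane up to $(0,\infty)$, and $1+\sigma gK_0(E+i0)$ is invertible for $E>0$. The spectral densities
\[\rho_g(E)=\tfrac1\pi\im K_g(E+i0)=(1+\sigma gK_0(E+i0))^{-1}\rho_0(E)(1+\sigma gK_0(E+i0)^*)^{-1}\]
are nonzero, nonnegative, and continuous in trace norm. The analogue of \eqref{bs} on $\R^n$ reads
\begin{equation}\label{ssf}
|\xi(E)|=\int_0^1\Tr\rho_g(E)\,dg.
\end{equation}
Moreover, $\mathcal S(E)=1-2\pi i\sigma Z(1+\sigma K_0(E+i0))^{-1}Z^*$, where $Z^*Z=\rho_0(E)$. Thus $(\mathcal S-1)(\mathcal S-1)^*=4\pi^2Z\rho_1Z^*$, and for integers $r\ge1$
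\begin{equation}\label{channels}
\Tr(\rho_0\rho_1)^r=\sum_jc_j^{2r},\qquad c_j=\frac{\sin\pi\beta_j}{\pi},\qquad \sum_jc_j<\infty.
\end{equation}

We write $K_g^L(z)=W^{1/2}(H_g-z)^{-1}W^{1/2}$ for the operators on $L\Omega$. They satisfy the same resolvent identity. By the Feynman--Kac formula, $\Tr(We^{-tH_g})$ converges to its counterpart on $\R^n$ for each $t>0$. The continuity theorem for Laplace transforms, together with \eqref{weyl}--\eqref{ssf}, gives for compact intervals $J\subset(0,\infty)$
\begin{equation}\label{macro}
\Tr\big(W\1_J(H_g)\big)\to\int_J\Tr\rho_g,\qquad \int_J\xi_L\to\int_J|\xi|.
\end{equation}

We fix $p=\frac{n+2}{n+4}\in(\frac12,1)$. We shall use H\"older's inequality in Schatten classes and the inequality $\|T+T'\|_p^p\le\|T\|_p^p+\|T'\|_p^p$, see \cite{McC}.

\begin{lemma}\label{schatten}
Let $e_j$ be orthonormal eigenfunctions of $H_g$ with eigenvalues at most $E_*$. Then for any scalars $a_j$
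\[\Big\|W^{1/2}\sum_ja_j\langle\cdot,e_j\rangle e_j\Big\|_{2p}^2\ls\sum_j|a_j|^2\|\chi e_j\|^2.\]
\end{lemma}
\begin{proof}
Let $\zeta\in C_0^\infty(B)$ equal $1$ on $\operatorname{supp}V$. Caccioppoli's inequality gives $\|\zeta e_j\|_{H^1}\ls\|\chi e_j\|$. So the right side controls the squared Hilbert--Schmidt norm of $\sum a_j\langle\cdot,e_j\rangle\zeta e_j$ as a map into $H_0^1(B)$. The embedding $H^1_0(B)\to L^2$ has singular values $O(j^{-1/n})$, so it belongs to the Schatten class of order $n+2$. It remains to note that $\frac1{2p}=\frac12+\frac1{n+2}$.
\end{proof}

For an operator $R$ with finite-dimensional domain, let
\[\Phi(R)=\log\det(1+R^*R).\]
Clearly $\Phi(R)\ls\|R\|_{2p}^{2p}$. For nonnegative matrices $G,G'$ we have
\begin{equation}\label{subadd}
\det(1+G)\le\det(1+G+G')\le\det(1+G)\det(1+G').
\end{equation}

\begin{lemma}\label{stable}
We have $|\Phi(R+R')-\Phi(R)|\le2\sum_j\log(1+s_j(R'))\ls\|R'\|_p^p$.
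\end{lemma}
\begin{proof}
By the singular value decomposition we may assume that $R'$ has rank one and norm $s$. The number $e^{\Phi(R)}$ is the Gram determinant of the map $x\mapsto(x,Rx)$. Replacing $R$ by $R+R'$ composes this map with the shear $(x,y)\mapsto(x,y+R'x)$. The shear has just one singular value larger than $1$, and it is at most $1+s$. So the Gram determinant grows by a factor of at most $(1+s)^2$. The reverse inequality follows by using $-R'$.
\end{proof}

\section{Main argument}
Let $A$ be the smaller of the operators $H^0,H_V$, and let $A'=A+W$ be the larger one. Denote their eigenvalues by $\la_j$ and $\tau_k$, and the eigenfunctions by $\varphi_j$ and $\psi_k$. Then $\la_j\le\tau_j\le\la_j+\|V\|_\infty$. We assume that $E\in I$ is not an eigenvalue of either operator. For both signs of $V$, the number $N=N^0(E)$ satisfies $\la_N<E<\tau_{N+1}$.

We call $\la_j$ \emph{exceptional} if $j>N$ and $\la_j<E$. We call $\tau_k$ exceptional if $k\le N$ and $\tau_k>E$. There are exactly $\xi_L(E)$ exceptional eigenvalues, and none if $E\in\EE_L$.

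Let $P$ and $Q$ be the projections onto the spans of $\varphi_1,\dots,\varphi_N$ and $\psi_1,\dots,\psi_N$. On the range of $Q$ we define
\[R_0=W^{1/2}|A'-E|^{-1/2},\qquad R=|A-E|^{1/2}(1-P)|A'-E|^{-1/2},\]
and we put
\[D=\sum_{j\le N}\log\frac{|\la_j-E|}{|\tau_j-E|},\qquad F=\log\det(1+R_0^*R_0+R^*R)\ge0.\]

\begin{lemma}\label{identity}
We have $|S_L(E)|^2\le e^{F-D}$, with equality if $E\in\EE_L$.
\end{lemma}
\begin{proof}
In the basis $\psi_1,\dots,\psi_N$, the nonnegative operator $Q(E-A)PQ$ has the matrix $U^*\operatorname{diag}(E-\la_j)U$, where $U=(\langle\psi_k,\varphi_j\rangle)_{j,k\le N}$. So its determinant is $|S_L|^2\prod_{j\le N}|\la_j-E|$. On the other hand,
\begin{align*}
Q(E-A)PQ&=Q\big(E-A'+W+(A-E)(1-P)\big)Q\\
&\le Q\big(|A'-E|+W+|A-E|(1-P)\big)Q,
\end{align*}
with equality if no eigenvalue is exceptional. The determinant of the last operator is $e^F\prod_{k\le N}|\tau_k-E|$.
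\end{proof}

We shall write $D$ in terms of $\xi_L=\sum_j\1_{[\la_j,\tau_j)}$. For $\eta>0$ let
\[D_1=\int_\eta^{X}\xi_L(E-t)\frac{dt}t,\qquad D_2=\sum_{\tau_k<E}\log^+\frac\eta{E-\tau_k}-\sum_{\la_j<E}\log^+\frac\eta{E-\la_j},\]
and let $D_3$ be the sum of $\log^+(|t-E|/\eta)$ over the exceptional eigenvalues $t$. Splitting each $\log(|t-E|/\eta)$ into its positive and negative parts, we get
\begin{equation}\label{Dsplit}
D\ge D_1+D_2-D_3,\qquad\text{and}\quad D=D_1+D_2\ \text{ if }E\in\EE_L.
\end{equation}

\begin{proof}[Proof of Theorem \ref{general}]
Since $\xi_L$ is a nonnegative integer, $\1_{\EE_L}\ge1-\xi_L$. So \eqref{density} follows from \eqref{macro}.

Now take $\eta=L^{-n}$. On $\EE_L$ we have $\log|S_L|^{-2}\le D_1+D_2$ because $F\ge0$. The first sum in $D_2$ has $O(L^n)$ terms, and each has integral at most $\eta$ in $E$. For any fixed $0<t_0<E_1$,
\[\int_ID_1\,dE\le\log(t_0L^n)\int_{E_1-t_0}^{E_2}\xi_L+O_{t_0}(1).\]
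We obtain \eqref{poly} by using \eqref{macro} and letting $t_0\to0$.
\end{proof}

For the sharp result we need two conditions on the container, depending on a number $\kappa\in[1,n]$. The first says that the impurity does not feel the walls at energy scales above $L^{-\kappa}$. The second says that only about $L^\kappa$ levels feel the impurity.

\medskip
\noindent\textbf{(A)} For every compact interval $J\subset(0,\infty)$ and every $\eps>0$,
\[\sup_{L^{-\kappa+\eps}\le\omega\le1}\int_J\|K_0^L(E+i\omega)-K_0(E+i\omega)\|\,dE\to0.\]

\noindent\textbf{(B)} There is an orthogonal projection $\Pi_0\le\1_{(-\infty,E_*]}(H^0)$, commuting with $H^0$, such that
\[\|\chi\Pi_0\|\ls L^{-10n},\qquad \operatorname{rank}\big(\1_{(-\infty,E_*]}(H^0)-\Pi_0\big)\ls L^\kappa(\log L)^n.\]

\begin{proposition}\label{prop}
Conditions {\rm(A)} and {\rm(B)} imply the conclusion of Theorem \ref{main}.
\end{proposition}

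We assume (A) and (B) until the end of Section 4. From now on $\eps\in(0,\frac12)$ is an auxiliary parameter and $\eta=L^{-\kappa-\eps}$. Let $I_L$ be the set of $E\in I$ at distance at least $L^{-n-1}$ from the spectra of $A$ and $A'$. By \eqref{weyl}, $|I\setminus I_L|\ls L^{-1}$.

We use the logarithmic variables
\[u_j=\log|\la_j-E|,\qquad v_k=\log|\tau_k-E|.\]
For an interval $J\subset\R$, let
\[\mu(J)=\sum_{\la_j\le E_*,\ u_j\in J}\frac{\|\chi\varphi_j\|^2}{|\la_j-E|}+\sum_{\tau_k\le E_*,\ v_k\in J}\frac{\|\chi\psi_k\|^2}{|\tau_k-E|}.\]
By \eqref{weyl} and H\"older's inequality,
\begin{equation}\label{mass}
\int_I\mu(J)\,dE\ls|J|,\qquad \int_I\mu(J)^p\,dE\ls|J|^p.
\end{equation}
This plays the role of the spectral cluster bounds in \cite{HWZ}.

\subsection{Small windows}
The next two lemmas describe the spectrum above and below the scale $L^{-\kappa}$.

\begin{lemma}\label{local}
Let $L\to\infty$ and $\omega\to0$ along a sequence with $\omega\ge L^{-\kappa+\eps}$. For $g\in[0,1]$ put
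\[M_g(f)=\omega^{-1}W^{1/2}f\big((H_g-E)/\omega\big)W^{1/2}.\]
If $f$ is Riemann integrable with compact support, then $\|M_g(f)-\rho_g(E)\int f\|_1\to0$ in measure. If also $f\ge0$, then $\Tr M_g(f)\to\Tr\rho_g(E)\int f$ in $L^1(I)$.
\end{lemma}
\begin{proof}
Fix $z$ with $\im z>0$. By (A) and the continuity of $K_0$, we have $\|K_0^L(E+\omega z)-K_0(E+i0)\|\to0$ in measure. By the resolvent identity the same holds for $K_g^L$ and $K_g$. Taking imaginary parts gives $\|M_g(P_z)-\rho_g\|\to0$ in measure, where $P_z(x)=\pi^{-1}\im(x-z)^{-1}$.

A real $f\in C_c(\R)$ can be approximated by finite linear combinations of the $P_z$ in the norm $\sup|\cdot|/P_i$. Indeed, one can take Riemann sums for $f*P_{iy}$ with $y$ small. Since $M_g$ preserves positivity, $M_g(f)\to\rho_g\int f$ in operator norm, in measure. Squeezing between continuous functions extends this to Riemann integrable $f$.

By Lemma \ref{schatten} and \eqref{weyl}, $\|M_g(f)\|_p$ is bounded in $L^1(I)$. Since $p<1$, the sums $\sum_{j>r}s_j(M_g(f))\le r^{1-1/p}\|M_g(f)\|_p$ are small in measure for large $r$, uniformly in $L$. As $\rho_g$ is of trace class, the convergence holds in trace norm.

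Finally, by \eqref{macro},
\[\int_I\Tr M_g(f)\,dE=\int f(x)\Tr\big(W\1_{I+\omega x}(H_g)\big)dx\to\int f\cdot\int_I\Tr\rho_g.\]
So the last assertion follows from Scheff\'e's lemma.
\end{proof}

\begin{lemma}\label{tiny}
Outside a subset of $I$ of measure $o(1)$, we have $\mu((-\infty,\log\eta])\ls L^{-1}$ and $|D_2|\ls L^{-1}$.
\end{lemma}
\begin{proof}
Let $\Pi=1-\Pi_0$ and $\tilde H=H^0+\Pi V\Pi$. Then $\|\tilde H-H_V\|\ls L^{-10n}$. Both $\tilde H$ and $H^0$ commute with $\Pi$, and they agree on the range of $\Pi_0$. By (B) and the min-max principle, their restrictions to the range of $\Pi$ have $O(L^\kappa(\log L)^n)$ eigenvalues below $E_2+1$. So we may assume that $E\in I_L$ and that none of these eigenvalues is within $3\eta$ of $E$.

Let $e$ be a normalized eigenfunction of $H^0$ or $H_V$ with eigenvalue within $\eta$ of $E$. Then $\|\Pi e\|\ls\eta^{-1}L^{-10n}$, and hence $\|\chi e\|\ls L^{1-9n}$. There are $O(L^n)$ such eigenvalues, all at distance at least $L^{-n-1}$ from $E$. This gives the first bound.

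Next, $\tilde H$ and $H^0$ have the same eigenvalues within $3\eta$ of $E$. The ordered eigenvalues of $\tilde H$ and $H_V$ differ by $O(L^{-10n})$. The function $\1_{t<0}\log^+(\eta/|t|)$ has slope $O(L^{n+1})$ on $|t|\ge\frac12L^{-n-1}$. Thus $|D_2|\ls L^nL^{n+1}L^{-10n}$.
\end{proof}

\subsection{The eigenvalue ratios}
We split the integral $D_1$ into pieces over intervals $[\omega,e\omega]$. Each piece has norm $O(1)$ in $L^1(I)$. By \eqref{bs} it equals $\int_0^1\Tr M_g(f)\,dg$, where $f(x)=|x|^{-1}\1_{[-e,-1]}(x)$.

By Lemma \ref{local}, dominated convergence in $g$, and \eqref{ssf}, the pieces with $L^{-\kappa+\eps}\le\omega\le L^{-\eps}$ converge to $|\xi|$ in $L^1(I)$. The convergence is uniform in $\omega$, since the sequence in the lemma is arbitrary. The number of other pieces is $O(\eps\log L)$. So for large $L$
\begin{equation}\label{D1}
\int_I\big|D_1-\kappa|\xi(E)|\log L\big|\,dE\ls\eps\log L.
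\end{equation}

To handle $D_3$, we take $\omega=L^{-\kappa+\eps}$ and apply Lemma \ref{local} to many disjoint subintervals of $(-1,0)$ and $(0,1)$. Since $\rho_g\ne0$, the number of eigenvalues of $A$ in $(E-\omega,E)$ and that of $A'$ in $(E,E+\omega)$ tend to infinity in measure. On the other hand, $\xi_L$ is bounded in $L^1(I)$. The exceptional eigenvalues are either the $\xi_L(E)$ largest ones of $A$ below $E$, or the $\xi_L(E)$ smallest ones of $A'$ above $E$. So outside a set of measure $o(1)$ they lie within $\omega$ of $E$, and then $D_3\le2\eps\,\xi_L(E)\log L$.

We combine this with \eqref{Dsplit}, \eqref{D1} and Lemma \ref{tiny}, and let $\eps\to0$. We obtain
\begin{equation}\label{Dlimit}
\Big(\kappa|\xi|-\frac D{\log L}\Big)_+\to0\quad\text{and}\quad\1_{\EE_L}\Big(\kappa|\xi|-\frac D{\log L}\Big)\to0\quad\text{in measure}.
\end{equation}

\subsection{The determinant}
By Lemma \ref{identity}, \eqref{Dlimit} and \eqref{gamma}, Proposition \ref{prop} will follow once we prove
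\begin{equation}\label{Flimit}
\frac F{\log L}\to\kappa\sum_j\beta_j(1-\beta_j)\quad\text{in measure}.
\end{equation}
Let $E\in I_L$. The matrix of $R$ is
\[R_{jk}=|\la_j-E|^{1/2}\langle\psi_k,\varphi_j\rangle|\tau_k-E|^{-1/2},\qquad k\le N<j,\]
and $(\tau_k-\la_j)\langle\psi_k,\varphi_j\rangle=\langle W\psi_k,\varphi_j\rangle$. So when $\tau_k<E<\la_j$, we have
\begin{equation}\label{entries}
R_{jk}=-\theta(u_j-v_k)w_{jk},\qquad\theta(t)=\frac1{1+e^{-t}},\qquad w_{jk}=\frac{\langle W\psi_k,\varphi_j\rangle}{|\la_j-E|^{1/2}|\tau_k-E|^{1/2}}.
\end{equation}
Note that $|\tau_k-E|\le X/2$ for $k\le N$. If also $\la_j\le E+X$, then $u_j$ and $v_k$ lie in
\[J_*=[-(n+1)\log L,\ \log X].\]

Fix a large integer $\ell$, and divide $\R$ into the blocks $J_i=[i\ell,(i+1)\ell)$, $i\in\mathbb Z$. We call a block \emph{main} if it is contained in $[(-\kappa+\eps)\log L,-\eps\log L]$. We divide the entries of $R$ into five cases, each excluding the previous ones.
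\begin{enumerate}
\item $\la_j>E+X$.
\item $\la_j$ or $\tau_k$ is exceptional.
\item $u_j$ and $v_k$ lie in different blocks.
\item $u_j$ and $v_k$ lie in the same block, which is not main.
\item $u_j$ and $v_k$ lie in the same main block.
\end{enumerate}
Only Case 5 contributes to the limit.

\medskip
\noindent\textbf{Case 1.} $\la_j>E+X$.

Let $R_1$ consist of these rows. Expanding $(\la_j-\tau_k)^{-1}$ in powers of $(\tau_k-E)/(\la_j-E)$, we get
\[R_1=-\sum_{r\ge0}(A-E)^{-r-\frac12}\1_{(E+X,\infty)}(A)\,W^{1/2}R_0\,(A'-E)^r.\]
The series converges geometrically. So by Lemma \ref{schatten},
\[\|R_1\|_{2p}\ls\|R_0\|_{2p}\ls\mu(J_*)^{1/2}.\]
Since $R_1$ and $R-R_1$ have orthogonal ranges, \eqref{subadd} gives
\[0\le F-\Phi(R-R_1)\le\Phi(R_0)+\Phi(R_1)\ls\mu(J_*)^p.\]
This is negligible by \eqref{mass}.

\medskip
\noindent\textbf{Case 2.} $\la_j$ or $\tau_k$ is exceptional.

These entries form a matrix $R_2$ of rank at most $\xi_L(E)$. By considering whether or not $|\la_j-E|\le2|\tau_k-E|$, we see that
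\[|R_{jk}|^2\le2|\langle\psi_k,\varphi_j\rangle|^2+4|w_{jk}|^2.\]
Thus $\|R_2\|_2^2\ls\xi_L(E)+\mu(J_*)^2$. By Lemma \ref{stable}, removing $R_2$ changes $\Phi$ by
\[O\Big(\xi_L(E)\log\big(2+\xi_L(E)+\mu(J_*)\big)\Big).\]
This is negligible, since $\xi_L$ and $\mu(J_*)/\log L$ are bounded in $L^1(I)$.

\medskip
The remaining entries are those with $\tau_k<E<\la_j\le E+X$. For a function $m(u,v)$, let $T[m]$ be the matrix $(m(u_j,v_k)w_{jk})$ over these indices. By \eqref{entries}, we need to compute $\Phi(T[\theta(u-v)])$.

Suppose that $m(u,v)=a(u)b(v)$ with $|a|\le\1_J$ and $|b|\le\1_{J'}$. Then $T[m]=Z_1^*Z_2$, where $Z_1,Z_2$ are operators as in Lemma \ref{schatten}. By H\"older's inequality,
\begin{equation}\label{product}
\|T[m]\|_p^p\ls\mu(J)^p+\mu(J')^p.
\end{equation}
Now let $J,J'$ be unit intervals, and suppose that $m$ has $C^{10}$ norm at most $c$ on the unit neighborhood of $J\times J'$. We cut $m$ off smoothly, expand it in a Fourier series, and apply \eqref{product} to each term. This gives
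\begin{equation}\label{smooth}
\|T[m\1_{J\times J'}]\|_p^p\ls c^p\big(\mu(J)^p+\mu(J')^p\big).
\end{equation}

\medskip
\noindent\textbf{Case 3.} $u_j$ and $v_k$ lie in different blocks.

Let $T_{\rm off}$ be this part of $T[\theta(u-v)]$. We write
\begin{equation}\label{d}
\theta(t)=\1_{t>0}+d(t).
\end{equation}
On a square $[a,a+1)\times[b,b+1)$ with integers $a\ne b$, the function $d(u-v)$ equals $\theta(u-v)-1$ if $a>b$ and $\theta(u-v)$ if $a<b$. So \eqref{smooth} applies with $c\ls e^{-|a-b|}$. The sum of $e^{-p|a-b|}$ over the squares in this case that meet $J_*\times J_*$ is $O(\ell^{-1}\log L)$.

For the step function we decompose the triangle dyadically. Consider the union of the sets $J_i\times J_{i'}$, $i>i'$, that meet $J_*\times J_*$. It is a disjoint union over $r\ge0$ of $O((2^r\ell)^{-1}\log L)$ rectangles with sides at most $2^r\ell$. We apply \eqref{product} to each rectangle. By \eqref{mass}, for large $L$ we get
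\begin{equation}\label{off}
\int_{I_L}\|T_{\rm off}\|_p^p\,dE\ls\frac{\log L}\ell+\sum_{r\ge0}\frac{\log L}{2^r\ell}(2^r\ell)^p\ls\ell^{p-1}\log L.
\end{equation}
Here it is essential that $p<1$. By Lemma \ref{stable}, removing $T_{\rm off}$ changes $\Phi$ by $O(\ell^{p-1}\log L)$ in $L^1(I_L)$.

\medskip
What remains is the orthogonal sum of the matrices $T_i=T[\theta(u-v)\1_{J_i\times J_i}]$. Its contribution is $\sum_i\Phi(T_i)$. By \eqref{smooth} and Lemma \ref{stable},
\begin{equation}\label{block}
\Phi(T_i)\ls_\ell\mu(J_i)^p.
\end{equation}

\medskip
\noindent\textbf{Case 4.} The block is not main.

At most $O(\log L)$ blocks meet $J_*$. By \eqref{block} and Lemma \ref{tiny}, those contained in $(-\infty,\log\eta]$ give a negligible contribution. The number of other blocks that meet $J_*$ and are not main is $O(\eps\log L)$. By \eqref{block} and \eqref{mass}, they contribute $O_\ell(\eps\log L)$ in $L^1(I)$.

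\medskip
\noindent\textbf{Case 5.} The block is main.

There are $(\kappa-2\eps)\ell^{-1}\log L+O(1)$ main blocks. In the next section we find functions $\Psi_\ell(E)$ such that, uniformly over the main blocks,
\begin{equation}\label{blocklimit}
\Phi(T_i)\to\Psi_\ell\ \text{ in }L^1(I)\text{ as }L\to\infty,
\end{equation}
and such that for each $E$
\begin{equation}\label{szego}
\lim_{\ell\to\infty}\ell^{-1}\Psi_\ell(E)=\sum_j\beta_j(1-\beta_j).
\end{equation}

Combining the five cases, we see that $F/\log L$ equals $(\kappa-2\eps)\Psi_\ell/\ell$ up to two errors. One tends to zero in measure, and the other has $L^1$ norm at most $C\ell^{p-1}+C_\ell\eps$. We let $L\to\infty$, then $\eps\to0$, and then $\ell\to\infty$. This gives \eqref{Flimit}.

\section{Evaluation of Case 5}
In this section, we prove \eqref{blocklimit} and \eqref{szego}. Let $\Theta_\ell$ be the operator on $L^2(0,\ell)$ with kernel $\theta(u-v)$. With $c_j$ as in \eqref{channels}, we define
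\[\Psi_\ell(E)=\sum_j\Phi(c_j\Theta_\ell).\]

\subsection{The limit of one block}
Take any sequence $L\to\infty$ and any main blocks $J_i$ along it. Write $J_i=[\log\omega,\log\omega+\ell)$, so that Lemma \ref{local} applies to $\omega$. Let $y_j=(\la_j-E)/\omega$ and $x_k=(E-\tau_k)/\omega$. Then $T_i$ has the entries
\[\omega^{-1}h(y_j,x_k)\langle W^{1/2}\psi_k,W^{1/2}\varphi_j\rangle,\qquad h(y,x)=\frac{y^{1/2}x^{-1/2}}{x+y},\qquad x_k,y_j\in[1,e^\ell).\]
Let $M$ and $M'$ be the maps in Lemma \ref{local} associated with $A$ and $A'$. Expanding the trace, we can write
\[\Tr(T_i^*T_i)^r=\int_{[1,e^\ell)^{2r}}\prod_{s=1}^rh(y_s,x_s)h(y_s,x_{s+1})\,d\pi_L,\qquad x_{r+1}=x_1.\]
Here $\pi_L$ is the atomic measure determined by
\[\int\prod_{s=1}^rf_s(x_s)\tilde f_s(y_s)\,d\pi_L=\Tr\prod_{s=1}^rM'\big(f_s(-\,\cdot)\big)M(\tilde f_s).\]
By the Cauchy--Schwarz inequality for each inner product, its total variation is at most
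\[\big(\Tr M(\1_{[1,e^\ell)})\,\Tr M'(\1_{(-e^\ell,-1]})\big)^r,\]
which is bounded in measure.

By Lemma \ref{local}, the integral against $\pi_L$ of a polynomial converges in measure to $\Tr(\rho_0\rho_1)^r$ times its Lebesgue integral. By the variation bound, the same holds for every continuous function on $[1,e^\ell]^{2r}$. The substitution $y=e^u$, $x=e^v$ shows that the operator with kernel $h$ on $L^2(1,e^\ell)$ is unitarily equivalent to $\Theta_\ell$. So by \eqref{channels},
\[\Tr(T_i^*T_i)^r\to\sum_j\Tr\big(c_j^2\Theta_\ell^*\Theta_\ell\big)^r\quad\text{in measure},\qquad r\ge1.\]
The case $r=1$ shows that $\|T_i\|_2$ is bounded in measure. Approximating $t^{-1}\log(1+t)$ by polynomials on bounded intervals, we get $\Phi(T_i)\to\Psi_\ell$ in measure. By \eqref{block} and \eqref{mass}, $\Phi(T_i)$ is bounded in $L^{1/p}(I)$. So the convergence holds in $L^1(I)$, which proves \eqref{blocklimit}.

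\subsection{A Szeg\H o type limit}
Since $\sum_jc_j<\infty$, the following lemma implies \eqref{szego} by dominated convergence. This completes the proof of Proposition \ref{prop}.

\begin{lemma}
Let $0\le\beta<1$ and $c=\pi^{-1}\sin\pi\beta$. Then $\Phi(c\Theta_\ell)\ls c\ell$ for $\ell\ge1$, and $\ell^{-1}\Phi(c\Theta_\ell)\to\beta(1-\beta)$ as $\ell\to\infty$.
\end{lemma}
\begin{proof}
With $d$ as in \eqref{d}, let $\tilde\Theta_\ell$ be the operator on $L^2(0,\ell)$ with kernel
\[\tfrac12\operatorname{sgn}(u-v)+\sum_{m\in\mathbb Z}(-1)^md(u-v+m\ell).\]
This is an antiperiodic convolution. Its eigenfunctions are $e^{itu}$ with $t\in\frac\pi\ell(2\mathbb Z+1)$. The Fourier transform of $\theta'(u)=\frac14\cosh^{-2}(u/2)$ is $\pi t/\sinh\pi t$, so the eigenvalues are
\[\frac1{it}+\hat d(t)=\frac{\pi}{i\sinh\pi t}.\]
The difference $\Theta_\ell-\tilde\Theta_\ell$ has the kernel $\frac12-\sum_{m\ne0}(-1)^md(u-v+m\ell)$. The constant gives an operator of rank one and norm $\ell/2$. The sum is smooth on $[0,\ell]^2$, and it decays exponentially, with all its derivatives, away from the corners $(0,\ell)$ and $(\ell,0)$. Expanding it in Fourier series on unit squares shows that its trace norm is $O(1)$. By Lemma \ref{stable},
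\[|\Phi(c\Theta_\ell)-\Phi(c\tilde\Theta_\ell)|\le2\log(1+c\ell/2)+Cc.\]
Next,
\[\Phi(c\tilde\Theta_\ell)=\sum_{t\in\frac\pi\ell(2\mathbb Z+1)}\log\Big(1+\frac{\sin^2\pi\beta}{\sinh^2\pi t}\Big).\]
The summand is even, integrable, and decreasing in $|t|$. So $\ell^{-1}\Phi(c\tilde\Theta_\ell)$ is at most $2Y(\beta)$ and converges to $Y(\beta)$, where
\[Y(\beta)=\frac1{2\pi}\int_\R\log\Big(1+\frac{\sin^2\pi\beta}{\sinh^2\pi t}\Big)dt.\]
The function $Y$ is continuous, $Y(0)=0$, and for $0<\beta<1$
\[Y'(\beta)=\int_\R\frac{\sin2\pi\beta}{\cosh2\pi t-\cos2\pi\beta}\,dt=1-2\beta.\]
Hence $Y(\beta)=\beta(1-\beta)\ls c$.
\end{proof}

\section{Balls and boxes}
By Proposition \ref{prop}, it remains to verify (A) and (B) in the three cases of Theorem \ref{main}.

\subsection{Condition (B)}
When $\kappa=n$, we take $\Pi_0=0$ and use \eqref{weyl}. So we only need to consider balls and cubes with $n\ge2$.

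Let $k=\lceil\log L\rceil$. Suppose that $e$ is a normalized eigenfunction of $H^0$ with eigenvalue $\la\le E_*$, and that it vanishes to order $k$ at the origin. Then $\tilde e(x,t)=e(x)\exp(t\sqrt\la)$ is harmonic in $n+1$ variables, and it also vanishes to order $k$. Let $r$ be the radius of $B$, and fix $r'=2r\exp(11n)$. By the orthogonality of homogeneous harmonic polynomials, for large $L$ we have
\[\|\chi e\|\ls\|\tilde e\|_{L^2(B_{2r})}\le(2r/r')^k\|\tilde e\|_{L^2(B_{r'})}\ls L^{-11n}.\]
So by \eqref{weyl}, $\|\chi\Pi_0\|\ls L^{-10n}$ whenever the range of $\Pi_0$ has an orthonormal basis of such eigenfunctions.

For the ball, we let $\Pi_0$ project onto the eigenfunctions with eigenvalue at most $E_*$ and angular momentum at least $k$. There are $O(k^{n-1})$ independent spherical harmonics of lower degree, and each radial problem has $O(L)$ eigenvalues below $E_*$. This gives (B) with $\kappa=1$.

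For the cube, $H^0$ has $O(L^2)$ distinct eigenvalues below $E_*$. In each eigenspace we take the subspace of functions vanishing to order $k$ at the origin. Its codimension is at most $k^n$. This gives (B) with $\kappa=2$.

\subsection{Condition (A) with $\kappa=1$}
This holds for any $\Omega$. Let $z=E+i\omega$ and $\mathcal R=(-\Delta-z)^{-1}$. Let $\zeta\in C_0^\infty(\Omega)$ equal $1$ near the origin, and put $\zeta_L=\zeta(\cdot/L)$. Then
\[(H^0-z)^{-1}\chi-\zeta_L\mathcal R\chi=(H^0-z)^{-1}[\Delta,\zeta_L]\mathcal R\chi.\]
The kernel of $\mathcal R$ and its gradient are $O(e^{-c\omega|x-y|})$ for $|x-y|\ge1$. So the right side has norm $O(\omega^{-1}L^ne^{-c\omega L})$, which tends to zero uniformly for $L^{-1+\eps}\le\omega\le1$.

\subsection{Condition (A) for boxes}
Let $n\ge2$, and let $\Omega$ be a box with sides $a_1,\dots,a_n$ parallel to the axes. Fix an even $b_0\in C_0^\infty(\R)$ with $b_0(s)=1$ for $s^2\le\max J+1$, and put $b(\zeta)=\prod_ib_0(\zeta_i)$. We split the symbol of the resolvent as
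\[\frac1{|\zeta|^2-z}=\frac{1-b(\zeta)}{|\zeta|^2-z}+i\int_0^\infty e^{itz}b(\zeta)e^{-it|\zeta|^2}dt.\]
By the method of images, the Dirichlet kernel associated with each term is a signed sum of free kernels over the reflected copies of $y$. For $x,y\in B$, all nontrivial copies are at distance $\gtrsim L$ from $x$. The first term is a symbol of order $-2$ uniformly in $z$, so its nontrivial images contribute $O(L^{-M})$ for every $M$.

Let $U_L(t,x,y)$ and $U_\infty(t,x,y)$ be the Dirichlet and free kernels associated with $b(\zeta)e^{-it|\zeta|^2}$. For $t\le cL$ with $c$ small, non-stationary phase gives $U_L-U_\infty=O(L^{-M})$ on $B\times B$. Also $|U_\infty|\ls t^{-n/2}$, so $\int_{cL}^\infty|U_\infty|^2dt\to0$. By Plancherel's theorem in $E$, condition (A) holds, even in the Hilbert--Schmidt norm, once we prove that
\begin{equation}\label{goalA}
\sup_{x,y\in B}\int_{cL}^\infty e^{-2\omega t}|U_L(t,x,y)|^2dt\to0,\qquad\omega=L^{-\kappa+\eps}.
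\end{equation}

The kernel $U_L$ is a product of $n$ bounded one-dimensional kernels. Up to conjugation, the $i$-th factor is a linear combination, with bounded coefficients, of two sums
\[\frac1L\sum_{m\in\mathbb Z}b_0\Big(\frac{\pi m}{La_i}\Big)\exp\big(2\pi\sqrt{-1}\,(m^2s/a_i^2+m\vartheta)\big),\qquad s=\frac{\pi t}{2L^2},\quad\vartheta\in\R.\]
Choose a power of two $\Lambda$, comparable to $L$, that exceeds the length of these sums. For $s>0$ define
\[G_\Lambda(s)=\max\Big\{\frac1{q(1+\Lambda^2|s-h/q|)}:\ 1\le q\le\Lambda,\ (h,q)=1,\ \Big|s-\frac hq\Big|\le\frac1{q\Lambda}\Big\}\le1.\]
The set is nonempty by Dirichlet's theorem. Weyl's inequality for quadratic exponential sums (see e.g. \cite[Lemma 3.18]{Bo}) says that the squared modulus of the $i$-th factor is $O_\delta(\Lambda^\delta G_\Lambda(s/a_i^2))$ for every $\delta>0$, uniformly in $\vartheta$.

We claim that for any fixed $C>1$ and all $S\gtrsim\Lambda^{-1-\delta}$,
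\begin{equation}\label{moments}
\frac1S\int_S^{CS}G_\Lambda(s)^r\,ds\ls\Lambda^{-r+2\delta},\qquad r=1,2.
\end{equation}
Indeed, the fraction with $h=0$ contributes at most $(\Lambda^2S)^{-1}\ls\Lambda^{-1+\delta}$ to $G_\Lambda$. For each $q$, only $O(qS)$ fractions with $h\ne0$ are relevant. Each of them contributes $O(q^{-r}\Lambda^{-2}\log\Lambda)$ to the integral. Summing over $q\le\Lambda$ gives \eqref{moments}.

Let
\[Y_{\Lambda,S}(a)=\frac1S\int_S^{2S}\prod_{i=1}^nG_\Lambda(s/a_i^2)\,ds.\]
In case (b), we keep two of the factors and use the Cauchy--Schwarz inequality and \eqref{moments} with $r=2$. This gives $Y_{\Lambda,S}\ls\Lambda^{-2+2\delta}$.

In case (c), we integrate over $a$ in a compact subset of $(0,\infty)^n$. Applying \eqref{moments} with $r=1$ in each variable $a_i$, we get $\int Y_{\Lambda,S}\,da\ls\Lambda^{-n+2n\delta}$. For each $\Lambda$ there are $O(\log\Lambda)$ powers of two $S$ in $[\Lambda^{-1-\delta},\Lambda^n]$. We apply Chebyshev's inequality and the Borel--Cantelli lemma, along a sequence $\delta\to0$. It follows that for almost every $a$ we have $Y_{\Lambda,S}(a)\ls_{a,\delta}\Lambda^{-n+3n\delta}$ for all these $\Lambda$ and $S$.

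So in both cases, for every $\delta>0$,
\[\int_T^{2T}|U_L(t,x,y)|^2dt\ls_\delta TL^{-\kappa+4n\delta},\qquad cL\le T\le L^{n+1}.\]
The range $t\ge L^{n+1}$ contributes $o(1)$ to \eqref{goalA}, because $U_L$ is bounded and $\omega\ge L^{-n}$. Summing over dyadic $T$, we bound the rest by
\[C_\delta\,\omega^{-1}L^{-\kappa+4n\delta}=C_\delta L^{-\eps+4n\delta}.\]
Choosing $\delta<\eps/(4n)$ gives \eqref{goalA}. This completes the proof of Theorem \ref{main}.

\end{document}
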